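\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{url}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{resulta}{Theorem A}
\newtheorem*{resultb}{Theorem B}
\newtheorem*{resultc}{Theorem C}
\newtheorem*{resultd}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{construction}[prop]{Construction}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Orb}{\mathfrak{O}}
\newcommand{\oo}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Failure of purity for $G$-zips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The main theorem of Yatsyshyn's paper \emph{Purity of $G$-zips} says that a zip
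group with finitely many orbits has affine orbits. We show that this statement
is false, so that it has no proof, simple or otherwise. In every characteristic
$p>0$ we write down an $F$-zip over an affine threefold whose open stratum is
not affine. The verification is elementary. We then prove that weak purity does
hold for all $G$-zips: the boundary of a stratum has pure codimension one in its
closure. The same example yields a Deligne--Lusztig variety which is not affine.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background and motivation}
Throughout, $k$ is an algebraically closed field containing $\fq$.

A stratification of a scheme is \emph{pure} if the inclusion of each stratum is
an affine morphism. It is \emph{weakly pure} if the boundary of each stratum has
pure codimension one in the closure of the stratum. On a locally noetherian
scheme the first property implies the second. For Newton strata, weak purity is
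due to de Jong and Oort \cite{dJO} and purity to Vasiu \cite{Vas}. Nicole, Vasiu
and Wedhorn \cite{NVW} proved purity for the strata of a truncated
Barsotti--Tate group when $p\geq5$.

Truncations of level one are generalized by the $F$-zips of Moonen and Wedhorn
\cite{MW} and by the $G$-zips of Pink, Wedhorn and Ziegler \cite{PWZ1,PWZ2}.
Their isomorphism classes are the orbits of a \emph{zip group} $E$ on a
reductive group $G$. Theorem A of \cite{Yat}, which reappears as
\cite[Theorem 2.2]{WY}, is the assertion
\begin{equation}\tag{$*$}\label{claim}
\text{if $E$ has finitely many orbits on $G$, then all of them are affine.}
\end{equation}
Purity and then weak purity of the strata of a $G$-zip are deduced from it in
\cite{Yat}; see also \cite[Proposition 3.33]{PWZ2}.

Important cases of \eqref{claim} follow from the Hasse invariants of Goldring
and Koskivirta \cite{GK}. These exist when $q$ is large compared with the root
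datum, and for every $q$ in the case of $F$-zips with two graded pieces. The
same paper shows that Hasse invariants can fail to exist for $p=2$, which does
not by itself contradict \eqref{claim}.

\subsection*{Results}
The aim of this work was a simpler proof of \eqref{claim} at full strength. That
aim cannot be met, because \eqref{claim} is false. Put $N=72q^6$.

\begin{resulta}
There is a zip datum on $G=\GL_{N,k}$, given by two opposite parabolic subgroups
and the $q$-Frobenius of their common Levi subgroup, which has finitely many
orbits, one of which is not affine.
\end{resulta}

The purity statement \cite[Theorem B]{Yat} fails as well.

\begin{resultb}
There is an $F$-zip of rank $N$ over an integral affine threefold $S/k$ whose
open stratum $Y$ is not affine. In particular $Y\hookrightarrow S$ is not an
affine morphism.
\end{resultb}

The example has many graded pieces, so it does not bear on the statements about
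Barsotti--Tate groups in \cite{NVW,Yat}. Weak purity survives in general, and we
give a proof which does not pass through affineness.

\begin{resultc}
Let $G$ be a connected reductive group over $\fq$, and let $Y$ be a stratum of a
$G$-zip over a locally noetherian $k$-scheme. Then every irreducible component
of $\overline Y\setminus Y$ has codimension one in $\overline Y$.
\end{resultc}

The example has a further consequence.

\begin{resultd}
For some permutation $w$, the Deligne--Lusztig variety $X(w)$ of $\GL_N$ over
$\fq$ is not affine.
\end{resultd}

It is known that $X(w)$ is affine when $q$ exceeds the Coxeter number
\cite[Theorem 9.7]{DL}, and when $w$ has minimal length in its twisted conjugacy
class \cite{OR,He,BR}. Orlik and Rapoport \cite{OR} expected non-affine examples
for small $q$. On the other hand, \cite[Corollary 3.9]{BHL} asserts that every
$X(w)$ is affine, and this is quoted in \cite{GS}. \emph{Theorem D contradicts
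that assertion.} We have not examined the argument of \cite{BHL} and do not
claim to locate an error in it. Our proof of Theorem D uses only Section 2 and
the theorems of Lang and Chevalley.

Several ideas come from elsewhere. The threefold $S$ and the functions on $Y$
are modelled on the lower and upper bounds of the Markov cluster algebra
\cite{BFZ}. The estimate on exponents in Proposition \ref{nonaffine} is in the
spirit of Kuroda's work on Hilbert's fourteenth problem \cite{Kur}. The gap
between affineness and codimension conditions was studied by Brenner \cite{Bre}.
In the proof of Theorem C, the reduction to a resolved surface singularity
follows \cite{dJO}, and the numerical invariant is a variant of the local second
Chern class of Wahl \cite{Wah}.

\subsection*{Content}
Section 1 fixes notation and translates orbits in $\GL_N$ into linear algebra.
Section 2 constructs the example, proves Theorem A, and identifies the false
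step in \cite{Yat}. Theorems B and C are proved in Section 3, and Theorem D in
Section 4.

\section{Preliminaries: Notation and basic facts}

\subsection*{Algebraic zip data}
A \emph{zip datum} $(G,P,Q,\varphi)$ consists of a connected reductive group $G$
over $k$, parabolic subgroups $P$ and $Q$, and an isogeny
$\varphi\colon P/R_uP\to Q/R_uQ$. (In \cite{Yat} the pair $(P,Q)$ is called
$(P',P)$.) Its zip group
\[
E=\{(b,b')\in P\times Q:\ \varphi(\bar b)=\bar b'\}
\]
acts on $G$ by $(b,b')\cdot g=bgb'^{-1}$.

We say that the datum is of \emph{Frobenius type} if $G$ is defined over $\fq$,
with Frobenius $F$, the groups $P$ and $Q$ have Levi subgroups $L$ and $F(L)$,
and $\varphi=F|_L$. In this case the number of orbits is finite and equals the
index of the Weyl group of $L$ in that of $G$
\cite[Proposition 7.3, Theorem 7.5]{PWZ1}.

The stack of $G$-zips of a given type is $[E\backslash G]$ for a datum of
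Frobenius type \cite[Proposition 3.11]{PWZ2}. Thus a $G$-zip over $S$ is given,
\'etale locally, by a morphism $g\colon S\to G$, and its \emph{strata} are
locally the subschemes $g^{-1}(\Orb)$ for the orbits $\Orb$.

\subsection*{$F$-zips and a variant}
Let $R$ be a $k$-algebra and $\sigma$ a permutation of $\{1,\dots,n\}$. A
\emph{flag} in a free $R$-module of finite rank is a finite ascending filtration
with free graded pieces.

\begin{definition}
A \emph{$\sigma$-zip} over $R$ is a free module $M$ of finite rank with two
flags $C,D$ of length $n$ and isomorphisms
$\varphi_i\colon(\gr^C_iM)^{(q)}\to\gr^D_{\sigma(i)}M$.
\end{definition}

We regard the $\varphi_i$ as $q$-linear maps. For the \emph{reversal}
$\sigma(i)=n+1-i$, a $\sigma$-zip is an $F$-zip with descending filtration
$C^j=C_{n+1-j}$. The only other case we need is $\sigma=\mathrm{id}$, in
Section 4.

Fix a decomposition $k^N=V_1\oplus\dots\oplus V_n$ into coordinate subspaces.
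Let $P$ and $Q$ be the stabilizers in $G=\GL_N$ of the flags
\[
C^{\rm st}_j=\bigoplus_{i\leq j}V_i,\qquad
D^{\rm st}_j=\bigoplus_{\sigma(i)\leq j}V_i .
\]
With $L=\prod\GL(V_i)$ this is a datum of Frobenius type. The groups $P,Q$ are
opposite for the reversal and equal for the identity. An element $g\in G(R)$
defines a $\sigma$-zip $M_g=(R^N,C^{\rm st},gD^{\rm st})$, in which $\varphi_i$
sends a standard basis vector $e\in V_i$ to the class of $ge$.

\begin{lemma}\label{dictionary}
Every $\sigma$-zip over $R$ with $\operatorname{rank}\gr^C_i=\dim V_i$ is
isomorphic to some $M_g$. For $g,g'\in G(k)$, we have $M_g\cong M_{g'}$ if and
only if $g$ and $g'$ lie in the same $E$-orbit.
\end{lemma}

\begin{proof}
For the first claim, choose a basis adapted to $C$, and take as columns of $g$
lifts of the images of the basis vectors under the $\varphi_i$. For the second,
$b\in G(k)$ carries the flags of $M_g$ to those of $M_{g'}$ exactly when
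$b\in P$ and $b':=g'^{-1}bg\in Q$. It then commutes with the $\varphi_i$ exactly
when $\bar b'=F(\bar b)$.
\end{proof}

\section{A non-affine orbit}

Put
\[
r=q^2,\qquad s=q^4,\qquad a=6rs=6q^6 .
\]
The index $t$ runs through $\zz/3$. Let $A$ be the subalgebra of
$k[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]$ generated by the $x_t$ and by the three
elements $c_t$ defined by
\begin{equation}\label{exchange}
x_{t+1}^{a}=x_{t-1}^{sa}+c_t\,x_t^{r}.
\end{equation}
Let $S=\Spec A$ and $Y=S\setminus V(x_1,x_2,x_3)$. By \eqref{exchange}, at most
one $x_t$ vanishes at any point of $Y$. We first show that $Y$ is not affine,
and then realize it as a stratum.

\begin{prop}\label{nonaffine}
The scheme $Y$ is not affine.
\end{prop}

\begin{proof}
Put $\lambda=2s^2$. Define three additive weights $\nu_t$ on Laurent monomials by
\[
\nu_t(x_{t-1})=1,\qquad\nu_t(x_t)=\lambda,\qquad\nu_t(x_{t+1})=s .
\]
Every $\psi\in\Gamma(Y,\oo_Y)$ is a Laurent polynomial.

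\smallskip
\emph{Claim: every monomial $m$ occurring in $\psi$ has $\nu_t(m)\geq0$ for
all $t$.}
\smallskip

By the claim, no sum $\sum x_t\psi_t$ with $\psi_t\in\Gamma(Y,\oo_Y)$ has a
nonzero constant term. So the $x_t$ generate a proper ideal of
$\Gamma(Y,\oo_Y)$, although they have no common zero on $Y$. Hence $Y$ is not
affine.

To prove the claim, put
\[
\alpha=\frac{2s^3-1}{4s^4-s},\qquad\beta=\frac{s}{4s^3-1},\qquad
\mu=\lambda-\alpha-\beta s .
\]
Then $\frac1{3s}\leq\alpha<\frac1{2s}$, $0<\beta<\frac1{2s}$ and
$0<\mu<\lambda$. Since $\alpha s+\beta\lambda=1$ and $\alpha\lambda+\beta=s$,
evaluation on the three variables gives
\begin{equation}\label{weights}
\nu_t=\alpha\,\nu_{t+1}+\beta\,\nu_{t-1}+\mu\deg_{x_t}.
\end{equation}
Let $-K$ be the minimum of $\nu_t(m)$ over all $t$ and all monomials $m$ of
$\psi$. Choose $t$ and $m$ attaining it, and suppose that $K>0$. If
$\deg_{x_t}m\geq0$, then \eqref{weights} gives $-K\geq-(\alpha+\beta)K$, which
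is impossible. So $\deg_{x_t}m=-j$ with $j>0$.

The monomial $T=x_{t+1}^a/x_{t-1}^{sa}$ has $\nu_t(T)=0$ and
$\nu_{t+1}(T)=as^2$. The locus $x_{t-1}x_{t+1}\neq0$ lies in $Y$, so
\[
\psi\in A\Bigl[\frac1{x_{t-1}x_{t+1}}\Bigr]
=k\Bigl[x_{t-1}^{\pm1},\,x_{t+1}^{\pm1},\,x_t,\,\frac{T-1}{x_t^r}\Bigr].
\]
Hence the coefficient of $x_t^{-j}$ in $\psi$ is divisible by
$(T-1)^{\lceil j/r\rceil}$. Multiplication by $T-1$ respects the cosets of
$T^{\zz}$ in the group of monomials. So the terms of $\psi$ with monomial in
$mT^{\zz}$ sum to $m\,h(T)$, where $h\in k[T^{\pm1}]$ is nonzero and divisible by
$(T-1)^{\lceil j/r\rceil}$. The extreme terms of $h$ give two monomials $m'$ and
$m''=m'T^d$ of $\psi$ in $mT^{\zz}$, with $d\geq j/r$. Therefore
\[
\nu_{t+1}(m'')=\nu_{t+1}(m')+das^2\geq-K+6s^3j .
\]
We have $\nu_t(m'')=-K$ and $\deg_{x_t}m''=-j$. Since
$6s^3\alpha\geq\lambda>\mu$, applying \eqref{weights} to $m''$ gives
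\[
-K\geq-(\alpha+\beta)K+(6s^3\alpha-\mu)j>-K .
\]
This contradiction proves the claim.
\end{proof}

The zip is assembled from six copies of one pair of flags. This pair trades $a$
copies of the vector $(x,y)$ for one copy of $(x^a,y)$. We describe a flag by
listing an adapted basis, with bars between the graded pieces.

\begin{construction}\label{pair}
For elements $x,y$ of a $k$-algebra, let $M(x,y)$ be the free module with basis
$e_1,f_1,\dots,e_a,f_a$. With $e_0=0$, put
\[
v_i=xe_i+yf_i-e_{i-1}\quad(1\leq i\leq a),\qquad f=\sum_{i=1}^ax^{i-1}f_i .
\]
Define the \emph{short flag} and the \emph{long flag} by
\begin{align*}
\text{short:}\quad&(e_1,f_1\mid e_2,f_2\mid\dots\mid e_a,f_a),\\
\text{long:}\quad&(v_2\mid\dots\mid v_a\mid e_a,f\mid f_a\mid f_{a-1}\mid\dots\mid f_2).
\end{align*}
The second list is a basis for all $x,y$, because one recovers from it first
$f_1$ and then $e_{a-1},\dots,e_1$. In every graded piece of rank two we
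\emph{mark} a vector. In the $i$-th piece of the short flag it is the class of
$v_i$, with coordinates $(x,y)$. In the middle piece of the long flag it is the
class of $v_1$, which has coordinates $(x^a,y)$ because
\[
\sum_{i=1}^ax^{i-1}v_i=x^ae_a+yf .
\]
\end{construction}

\begin{lemma}\label{basis}
Let $x,y\in k$, not both zero. Then $v_1,\dots,v_a$ extend to a basis
$v_1,u_1,\dots,v_a,u_a$ of $M(x,y)$ in which the two flags are
\begin{align*}
\text{\upshape short:}\quad&(v_1,u_1\mid v_2,u_2\mid\dots\mid v_a,u_a),\\
\text{\upshape long:}\quad&(v_2\mid\dots\mid v_a\mid v_1,u_a\mid u_{a-1}\mid\dots\mid u_1).
\end{align*}
\end{lemma}

\begin{proof}
Consider the linear forms $\xi_i=ye_i^*-xf_i^*+f_{i+1}^*$ for $1\leq i\leq a$,
where $f_{a+1}^*=0$. They vanish on all $v_j$. Put $u_i=e_i$ if $y\neq0$, and
$u_i=\sum_{j\leq i}x^{j-1}f_j$ if $y=0$. In both cases $\xi_j(u_i)\neq0$ exactly
when $j=i$.

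The vectors $v_i,u_i$ lie in the $i$-th member of the short flag, and $\xi_i$
vanishes on the preceding member. The class of $v_i$ in the $i$-th graded piece
is nonzero and is killed by $\xi_i$, while the class of $u_i$ is not killed. So
these classes form a basis. This describes the short flag.

For $1\leq i<a$, the member of codimension $i$ of the long flag is spanned by
$v_2,\dots,v_a,e_a,f$ and the $f_j$ with $j\geq i+2$. The independent forms
$\xi_1,\dots,\xi_i$ kill these vectors. So this member is their common kernel,
which is spanned by $v_1,\dots,v_a,u_{i+1},\dots,u_a$. This describes the long
flag.
\end{proof}

\begin{construction}\label{zip}
Over $A$, consider the following six modules, each with flags $C$ and $D$:
\[
\begin{array}{lll}
M_t=M(x_t,\,x_{t-1}^{r}),& C\text{ short},& D\text{ long};\\[2pt]
M_t'=M(x_{t-1}^{rq},\,x_t^{q}),& C\text{ long},& D\text{ short}.
\end{array}
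\]
Call $M_t'$ the \emph{successor} of $M_t$, and $M_{t+1}$ the successor of $M_t'$.
Let $M$ be the direct sum of the six modules. Its rank is $12a=N$.

Order the summands in any way and concatenate their flags $C$ to a flag $C$ of
$M$. Concatenate the flags $D$ of their successors to a flag $D$ of $M$, in the
same order if $\sigma=\mathrm{id}$ and in the opposite order if $\sigma$ is the
reversal. The rank sequences $(2,\dots,2)$ and $(1,\dots,1,2,1,\dots,1)$ are
palindromes. So in both cases $\sigma$ matches each piece of $\gr^C$ of a
summand with a piece of the same rank of $\gr^D$ of its successor.

In the bases of Construction \ref{pair}, let $\varphi_i$ have matrix $(1)$ on
the pieces of rank one. On the pieces of rank two let it have matrix
\[
\begin{pmatrix}0&1\\1&0\end{pmatrix}\ \text{ from $M_t$ to $M_t'$},\qquad
\begin{pmatrix}1&c_t\\0&1\end{pmatrix}\ \text{ from $M_t'$ to $M_{t+1}$}.
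\]
This makes $M$ a $\sigma$-zip over $A$.
\end{construction}

The $q$-linear maps $\varphi_i$ \emph{send marked vectors to marked vectors}.
Indeed, by \eqref{exchange} they act as
\begin{align*}
(x_t,\,x_{t-1}^r)&\longmapsto(x_{t-1}^{rq},\,x_t^q),\\
(x_{t-1}^{rqa},\,x_t^q)&\longmapsto(x_{t-1}^{sa}+c_tx_t^r,\,x_t^r)
=(x_{t+1}^a,\,x_t^r).
\end{align*}

\begin{prop}\label{fibres}
\textup{(i)} The fibres of $M$ at the points of $Y(k)$ are isomorphic
$\sigma$-zips.

\textup{(ii)} At a point of $S(k)\setminus Y(k)$, the relative position of $C$
and $D$ differs from their relative position on $Y(k)$.
\end{prop}

\begin{proof}
(i) At a point of $Y(k)$, Lemma \ref{basis} applies to all six summands. It
gives a basis $\mathcal B$ of the fibre in which $C$ and $D$ are coordinate
flags independent of the point. Each piece of rank two has a basis $(v,u)$ with
$v$ marked. On such pieces $\varphi_i$ therefore has the form
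\[
v\mapsto v',\qquad u\mapsto\kappa(u'+\theta v'),\qquad\kappa\in k^\times,\
\theta\in k .
\]
In every piece of rank two of $\gr^D$, replace $u'$ by $u'+\theta v'$. In $M'_t$
this adds a multiple of $v_i$ to each $u_i$, and in $M_t$ it adds a multiple of
$v_1$ to $u_a$. Since $a\geq2$, the lists in Lemma \ref{basis} show that the
added vector always lies in a strictly earlier member of $C$. So the new basis
is still adapted to both flags, and its classes in $\gr^C$ are unchanged.

Now $\varphi$ sends the class of each $b\in\mathcal B$ to the class of
$\kappa_b\,\pi(b)$, where $\kappa_b\in k^\times$ and the permutation $\pi$ is
independent of the point. Rescale each $b$ by $\tau_b\in k^\times$ with
$\tau_{\pi(b)}=\kappa_b\tau_b^q$. This is possible: on a cycle of $\pi$ of
length $\ell$, the conditions reduce to one equation
$\tau=\kappa\tau^{q^\ell}$ with $\kappa\neq0$. After rescaling, all $\kappa_b$
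equal $1$, and the description of the fibre no longer depends on the point.

(ii) Let $\gr_j^D$ be the piece given by $v_2\in M_1$, and let $\gr_i^C$ be the
piece given by $e_1,f_1\in M_1$. Then $\dim\gr_i^C\gr_j^DM$ is $1$ if
$v_2\in\langle e_1,f_1\rangle$ and $0$ otherwise. Since
$v_2=x_1e_2+x_3^rf_2-e_1$, this dimension is $0$ on $Y$ and $1$ outside $Y$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take for $\sigma$ the reversal. The corresponding zip datum is of Frobenius
type, so it has finitely many orbits. By Lemma \ref{dictionary} we have
$M\cong M_g$ for a morphism $g\colon S\to\GL_N$. By that lemma and Proposition
\ref{fibres}, there is an orbit $\Orb$ such that the subscheme $g^{-1}(\Orb)$
has the same $k$-points as $Y$. As $Y$ is open and reduced,
\begin{equation}\label{stratum}
Y=g^{-1}(\Orb)=S\times_{\GL_N}\Orb .
\end{equation}
If $\Orb$ were affine, then $Y$ would be affine. This contradicts Proposition
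\ref{nonaffine}.
\end{proof}

\begin{remark}
The proof of \eqref{claim} in \cite[Section 2]{Yat} rests on the claim that the
reduced identity component of the stabilizer of $g$, viewed in $P$, lies in
$R_uP$. This claim already fails for $\GL_3$. If it held, the stabilizer would
have dimension $\dim(R_uP\cap gR_uQg^{-1})$, which depends only on $PgQ$. The
irreducible variety $PgQ$ would be a finite union of orbits of equal dimension,
and hence a single orbit. But for $L=\GL_2\times\GL_1$ there are three orbits
and only two double cosets.
\end{remark}

\section{Purity and weak purity of the stratification}

\begin{proof}[Proof of Theorem B]
For the reversal, $M$ is an $F$-zip over $S$. By \eqref{stratum} the open set
$Y$ is one of its strata, and by Proposition \ref{nonaffine} it is not affine.
\end{proof}

For Theorem C we use two standard facts about a complete normal noetherian local
domain $R$ of dimension two. Every proper birational model of $\Spec R$ is
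dominated by a regular one \cite{Lip2}. On a regular model, the intersection
form on divisors supported in the closed fibre is negative definite
\cite[Lemma 14.1]{Lip1}.

\begin{prop}\label{hartogs}
Let $\Orb$ be an orbit of a zip datum of Frobenius type. Let $R$ be a
$k$-algebra as above, with punctured spectrum $X^\circ$. If $g\in G(R)$ maps
$X^\circ$ into $\Orb$, then it maps $\Spec R$ into $\Orb$.
\end{prop}

\begin{proof}
\emph{Step 1: the stabilizer.}
Embed $G$ in $\GL(W)$ over $\fq$. Let $W_1$, $W_2$, $\overline W_1$ and
$\overline W_2$ denote the space $W$ on which $(b,b')\in E$ acts through $b$,
$b'$, $\bar b\in L$ and $\bar b'=F(\bar b)$ respectively. Then $\overline W_2$
is the Frobenius twist of $\overline W_1$. Moreover, $W_i$ and $\overline W_i$
have $E$-stable filtrations with the same subquotients. These are the weight
filtrations of cocharacters defining $(P,L)$ and $(Q,F(L))$.

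Fix $g_0\in\Orb(k)$, and let $H$ be the reduced identity component of its
stabilizer. Then $g_0\colon W_2\to W_1$ is an isomorphism of $H$-modules. So the
weights of a cocharacter of $H$ on $W_2$ equal its weights on $W_1$, and also
equal $q$ times those weights. Hence they all vanish. Thus $H$ contains no
nontrivial torus, and $H$ is unipotent.

The map $E/H\to\Orb$ is finite and surjective. After replacing $R$ by its
normalization in a finite extension of its fraction field, we may assume that
$g|_{X^\circ}$ lifts to $X^\circ\to E/H$. Pulling back $E\to E/H$ gives an
$H$-torsor on $X^\circ$, and hence a vector bundle for every $H$-module. For an
$E$-module $V$, this bundle is canonically $V\otimes\oo_{X^\circ}$. Under these
identifications, $g_0\colon W_2\to W_1$ induces the matrix $g$.

\smallskip
\emph{Step 2: a numerical invariant.}
A complete $H$-stable flag in an $E$-module $V$ gives a flag of subbundles of
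$V\otimes\oo_{X^\circ}$. Its graded pieces are trivialized, up to constants,
because $H$ is unipotent. Only finitely many such flags occur below. Choose a
regular proper birational model $X\supset X^\circ$ of $\Spec R$ on which all of
them extend to flags of subbundles of the respective $V\otimes\oo_X$. The graded
pieces of an extended flag are then $\oo_X(Z_1),\oo_X(Z_2),\dots$, for
well-defined divisors $Z_j$ supported in the closed fibre. Put
\[
\epsilon(V)=\sum_jZ_j^2 .
\]

We check that this is independent of the flag. By the usual Jordan--H\"older
induction, any two complete $H$-stable flags are joined by a chain in which one
member changes at a time. For such a change, the relevant two-dimensional
subquotient has two stable lines, so it is a trivial $H$-module. On $X$ we get a
bundle $\mathcal V$ of rank two, with a basis $b_1,b_2$ over $X^\circ$, and
exact sequences
\begin{gather*}
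0\to\oo(Z_1)b_1\to\mathcal V\to\oo(Z_2)b_2\to0,\\
0\to\oo(Z_2')b_2\to\mathcal V\to\oo(Z_1')b_1\to0 .
\end{gather*}
Comparing determinants gives $Z_1'-Z_1=Z_2-Z_2'=:\Delta$. The divisor $\Delta$
is the zero scheme of the composite $\oo(Z_1)\to\mathcal V\to\oo(Z_1')$. So the
two line subbundles coincide on $\Delta$, and $\Delta\cdot Z_1=\Delta\cdot Z_2'$.
It follows that
\[
(Z_1')^2+(Z_2')^2=(Z_1+\Delta)^2+(Z_2')^2=Z_1^2+(Z_2'+\Delta)^2=Z_1^2+Z_2^2 .
\]

\smallskip
\emph{Step 3: the invariant vanishes.}
The number $\epsilon$ is additive in $E$-stable filtrations, since these give
constant subbundles. Thus $\epsilon(W_i)=\epsilon(\overline W_i)$. Next,
$\epsilon(W_1)=\epsilon(W_2)$, because $g$ is an automorphism of
$W\otimes\oo_X$. Finally, the Frobenius twist of a flag in $\overline W_1$
yields the Frobenius pullback of the flag of bundles, which multiplies each
$Z_j$ by $q$. Hence
\[
\epsilon(\overline W_1)=\epsilon(\overline W_2)=q^2\epsilon(\overline W_1).
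\]
So $\epsilon(\overline W_1)=0$. By negative definiteness, all $Z_j$ vanish for
$\overline W_1$.

\smallskip
\emph{Step 4: extension.}
Let $B\supset H$ be a Borel subgroup of $E$, and apply Step 3 to a complete
$B$-stable flag of $\overline W_1$. This flag defines morphisms
\[
E/H\longrightarrow E/B\longrightarrow\Fl(W),
\]
where $\Fl(W)$ is the variety of complete flags. The first is affine, because
the homogeneous space $B/H$ of a connected solvable group is affine. The second
is finite, because $E/B$ is the flag variety of $L\subset\GL(W)$.

Consider the composite $X^\circ\to\Fl(W)$. The trivializations of Step 2 give
its Pl\"ucker vectors, which lie in $\bigwedge^jW\otimes R$ since $R$ is normal.
As all $Z_j$ are zero, these vectors vanish nowhere on $X$, and hence nowhere on
$\Spec R$. So the composite extends to $\Spec R$.

Now $(E/H)\times_{\Fl(W)}\Spec R$ is an affine $R$-scheme with a section over
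$X^\circ$. The section extends, because $\Gamma(X^\circ,\oo)=R$. The resulting
morphism $\Spec R\to E/H\to\Orb\subset G$ agrees with $g$ on $X^\circ$, and
therefore everywhere.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $z$ be the generic point of a component of $\overline Y\setminus Y$, and let
$R_0$ be the strict henselization of $\oo_{\overline Y,z}$. Over $R_0$ the
$G$-zip is given by some $g\in G(R_0)$. This element maps the punctured spectrum
into an orbit $\Orb$ and the closed point outside $\Orb$. Since $Y$ is dense in
$\overline Y$, we have $\dim R_0\geq1$.

Suppose that $\dim R_0\geq2$. Complete $R_0$, divide by a prime ideal with
two-dimensional quotient, and normalize. The resulting ring $R$ is as in
Proposition \ref{hartogs}, and only its closed point lies over $z$. This
contradicts that proposition.
\end{proof}

\section{Application to Deligne--Lusztig varieties}

The variety $X(w)$ consists of the complete flags $\mathcal G$ of $k^N$ such
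that $\mathcal G$ and $F(\mathcal G)$ are in relative position $w$.

\begin{proof}[Proof of Theorem D]
Use Construction \ref{zip} with $\sigma=\mathrm{id}$, and identify $M$ with
$M_g$. Then $C=C^{\rm st}$ is constant and fixed by $F$, and $D=gC$.

On $Y$ the marked vectors vanish nowhere. So they refine $C$ to a complete flag
$\mathcal F(z)$, which depends algebraically on $z\in Y$. Since $\varphi$
preserves marked vectors, the analogous refinement of $D$ is
$g(z)F(\mathcal F(z))$. By Lemma \ref{basis}, the relative position $w$ of these
two complete flags is independent of $z\in Y(k)$.

By Lang's theorem,
\[
\widetilde S=\{(z,h)\in S\times\GL_N:\ h^{-1}F(h)=g(z)\}
\]
is finite \'etale and surjective over $S$. In particular it is affine. Let
$\widetilde Y\subset\widetilde S$ be the preimage of $Y$. Since
$F(h\mathcal F(z))=hg(z)F(\mathcal F(z))$, we obtain a morphism
\[
\rho\colon\widetilde Y\to X(w),\qquad(z,h)\mapsto h\mathcal F(z).
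\]

Let $Z\subset\widetilde S\times X(w)$ be the closed set of triples
$(z,h,\mathcal G)$ such that $\mathcal G$ refines $hC$. For such a triple,
$F(\mathcal G)$ refines $F(h)C=hg(z)C$. So the relative position of $C$ and $D$
at $z$ is the one determined by $w$, and Proposition \ref{fibres}(ii) gives
$z\in Y$. Thus $Z\subset\widetilde Y\times X(w)$. The graph of $\rho$ lies in
$Z$ and is closed in $\widetilde Y\times X(w)$. Hence it is closed in
$\widetilde S\times X(w)$.

If $X(w)$ were affine, then $\widetilde Y$ would be affine. By Chevalley's
theorem, a variety which is the image of an affine variety under a finite
surjective morphism is affine. So $Y$ would be affine, contrary to Proposition
\ref{nonaffine}.
\end{proof}

\end{document}
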